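\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\inv}{^{-1}}
\newcommand{\dia}{\diamond}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\gAut}{\mathbf{Aut}}
\DeclareMathOperator{\gInt}{\mathbf{Int}}
\DeclareMathOperator{\gSpin}{\mathbf{Spin}}
\DeclareMathOperator{\gPGO}{\mathbf{PGO}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\charac}{char}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title[Trialitarian automorphisms and Albert algebras]{Trialitarian
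  automorphisms and the classification of Albert algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We classify the outer automorphisms of order~$3$ of every simply
  connected or adjoint group of type~$\mathrm{D}_4$ over every field.
  Their conjugacy classes correspond to the symmetric compositions
  that satisfy two explicit conditions, one on the norm and one on a
  cup product. The main step is to prove that Albert algebras over an
  arbitrary field are determined by their invariants $f_3$, $f_5$,
  $g_3$, which answers a question of Serre and Rost. It follows that
  groups of type~$\mathrm{D}_4$ with trivial Tits algebras are
  determined by their cubic algebra and the invariants $f_3$, $g_3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected or adjoint simple group of
type~$\mathrm{D}_4$ over a field $F$. The three extremal vertices of
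its Dynkin diagram form the spectrum of a cubic \'etale $F$-algebra
$L$, and there is an exact sequence of group schemes
\[
1\to\gInt(G)\to\gAut(G)\to\gAut(L)\to1.
\]
An element of order~$3$ of $\gAut(G)(F)$ that acts nontrivially on $L$
is called a trialitarian automorphism. For $G=\gPGO^+(n)$, with $n$ a
$3$-fold Pfister form, Chernousov, Knus and Tignol \cite{CKT} matched
the conjugacy classes of these automorphisms with the isomorphism
classes of normalized symmetric compositions of norm $n$. This covers
the case where $L$ is split; see also \cite{CEKT}. When $L$ is a field
and $\charac F\neq2$, Knus and Tignol \cite{KT} showed that the
classes correspond to those symmetric compositions which induce a
cyclic composition attached to $G$. An isomorphism problem remains,
since one has to decide which compositions give rise to the same
group. Our aim is to solve this problem, and so to list the conjugacy
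classes for all $G$ and all $F$.

The answer is Theorem~\ref{thm:main}. Trialitarian automorphisms exist
only if the Tits algebras of $G$ are trivial. Such a group has two
invariants, a $3$-fold Pfister form $f_3(G)$ and a class
$g_3(G)\in H^3(F,\Z/3(2))$. A symmetric composition $\Sigma$ has a
norm $n_\Sigma$ and a class $a(\Sigma)\in H^2(F,\Z/3(2))$, which is
zero for para-octonions and comes from the underlying algebra of
degree~$3$ for Okubo compositions. The conjugacy classes are in
bijection with the pairs $(\chi,\Sigma)$, where $\chi\in H^1(F,\Z/3)$
has underlying algebra $L$ and
\[
n_\Sigma\simeq f_3(G),\qquad \chi\cup a(\Sigma)=g_3(G).
\]
The hard part is the sufficiency of these conditions. We deduce it
from Theorem~\ref{thm:albert}: \emph{two Albert algebras over any
field are isomorphic if they have the same invariants $f_3$, $f_5$ and
$g_3$.}

Our model is Springer's proof that anisotropic quadratic forms stay
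anisotropic in odd degree. For a cubic form, Springer's interpolation
replaces a point of degree $n$ by a cycle of degree $2n-3$, which is
of no use for large $n$. An isomorphism over an extension of degree
$n$ carries more information than a point. It allows interpolation by
polynomials of degree at most $n/2$ on which the quadratic invariants
agree identically, and the cubic invariants then agree at a point of
degree at most $n/2$. This classifies the anisotropic twisted
compositions with a given quadratic form. To pass to Albert algebras
we join two embeddings of a cubic algebra by a rational curve, and use
that torsors on the affine line are constant.

Whether the invariants classify Albert algebras was asked by Serre and
Rost; see \cite{Se}, \cite[\S14]{Pe} and \cite{GH}. The question is
recorded as open in \cite{PT}. The reduced case goes back to Springer.
Parimala, Sridharan and Thakur \cite{PST} settled the case of algebras
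with a common simple subalgebra of dimension~$9$, and we use their
theorem constantly. Rost \cite{Ro} showed, by means of orders and
theorems of Cassels--Pfister type, that algebras with the same
invariants become isomorphic over an extension of degree prime to~$3$.
Section~\ref{sec:line} proves the version of his result that we need,
with tools of the same kind. First Tits constructions are treated in
the preprint \cite{CLP}, where it is also deduced that a quadratic
extension suffices in general. Our proofs do not depend on \cite{Ro}
or \cite{CLP}.

\medskip

The field $F$ has characteristic~$0$ from \S\ref{sub:twisted} to the
end of \S\ref{sub:zero}. Elsewhere it is arbitrary.

\section{Albert algebras and twisted compositions}

\subsection{Invariants}

We write $N$, $T$ and $x\mapsto x^\#$ for the norm, the trace and the
adjoint of an Albert algebra $J$, and $\times$ for the bilinearization
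of the adjoint. In characteristic~$2$, Albert algebras are understood
as quadratic Jordan algebras. Either $N$ is anisotropic and $J$ is a
\emph{division algebra}, or $J$ is \emph{reduced}, i.e., of the form
$\Her_3(C,\Gamma)$ with $C$ an octonion algebra. For $u\in J^\times$,
the isotope $J^{(u)}$ has unit $u\inv$ and norm $N(u)N$. The group
$H^i(F,\Z/3(2))$ is $H^i(F,\mu_3^{\otimes2})$ if $\charac F\ne3$, and
is defined by logarithmic differentials if $\charac F=3$. The
following facts can be found in \cite[Ch.~IX]{KMRT}, \cite{GPR} and
\cite{Pe}.

\begin{enumerate}
\item[(A1)] To $J$ are attached Pfister forms $f_3(J)$ and $f_5(J)$,
  compatibly with field extensions. We write $0$ for a hyperbolic
  form. They classify reduced algebras \cite[41.21]{GPR}. For
  $J=\Her_3(C,\Gamma)$, the form $f_3(J)$ is the norm of $C$. Such an
  algebra is split if $f_3(J)=0$, and has $f_5(J)=0$ if it contains a
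  nonzero nilpotent. If $\charac F\neq2$, the pair $(f_3,f_5)$ and the
  trace form $T(x^2)$ determine each other \cite[\S22]{GMS}.
\item[(A2)] The invariant $g_3(J)\in H^3(F,\Z/3(2))$ vanishes if and
  only if $J$ is reduced. For a first Tits construction,
  $g_3(J(A,c))=[A]\cup(c)$. (See \cite{PR97} for characteristic~$3$.)
  In particular, a division algebra stays a division algebra over
  extensions of degree prime to~$3$. Isotopes of $J$ have the same
  $f_3$ and $g_3$ as $J$.
\item[(A3)] A central simple subalgebra of dimension~$9$ of $J$ is the
  algebra $H=H(B,\tau)$ of symmetric elements in an algebra $B$ of
  degree~$3$ with unitary involution $\tau$. The center $K$ of $B$ is
  a quadratic \'etale $F$-algebra, possibly split. The inclusion of
  $H$ extends to an isomorphism of $J$ with a second Tits construction
  $J(B,\tau,u,\mu)=H\oplus B$, where $u\in H^\times$, $\mu\in
  K^\times$, $\Nrd(u)=\mu\bar\mu$, and
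  \begin{equation}\label{eq:tits}
  (h,y)^\#=\bigl(h^\#-yu\tau(y),\ \bar\mu\,\tau(y)^\#u\inv-hy\bigr).
  \end{equation}
  The trace form does not depend on $\mu$. The algebra is reduced if
  $\mu\in\Nrd(B^\times)$, and it becomes $J(B,\mu)$ over $K$.
\end{enumerate}

\subsection{Twisted compositions}\label{sub:twisted}

From now on $\charac F=0$. We often use that a connected reductive
$F$-group has a Zariski dense set of $F$-points.

Let $L\subset J$ be a cubic \'etale subalgebra and let $V=L^\perp$.
Then $V$ is a free $L$-module of rank~$8$ under $\ell v=-\ell\times v$.
Writing $v^\#=-Q(v)+\beta(v)$ with $Q(v)\in L$ and $\beta(v)\in V$
defines a nonsingular quadratic form $Q$ over $L$ and a quadratic map
$\beta$. This is the \emph{twisted composition} of $(J,L)$, and we
write $J=J(V)$; see \cite[\S36, \S38.A]{KMRT}. For $\ell\in L$ and
$v\in V$ we have
\begin{gather}
  (\ell+v)^\#=\bigl(\ell^\#-Q(v)\bigr)+\bigl(\beta(v)-\ell v\bigr),
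  \label{eq:adj}\\
  N(\ell+v)=N(\ell)-T\bigl(\ell Q(v)\bigr)+N(v),\label{eq:norm}\\
  \beta(\ell v)=\ell^\#\beta(v),\qquad Q(\beta(v))=Q(v)^\#,\qquad
  b_Q(v,\beta(v))=N(v).\notag
\end{gather}
The trace form of $J$ is $T(\ell^2)+2T(Q(v))$, so it depends only on
$L$ and $Q$. Isomorphisms $V\to V'$ are the restrictions of the
isomorphisms $J(V)\to J(V')$ that are the identity on $L$.

For $\lambda\in L^\times$ we embed $L$ in $J^{(\lambda)}$ by
$\ell\mapsto\ell\lambda\inv$. The resulting twisted composition
$V_\lambda$ is the $L$-module $V$ with the maps $\lambda^\#Q$ and
$\lambda\beta$. Its cubic form is $N(\lambda)N$.

For $v\in V$, put
\[
\delta(v)=N(v)^2-4N\bigl(Q(v)\bigr),\qquad H(v)=L+Lv+L\beta(v).
\]
For example, if $L$ is the diagonal of $M_3(F)^+\subset J$ and
$v=(v_{ij})$ is a matrix with zero diagonal, then
\begin{equation}\label{eq:delta}
\delta(v)=(v_{12}v_{23}v_{31}-v_{21}v_{32}v_{13})^2.
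\end{equation}

\begin{lemma}\label{lem:Hv}
  If $\delta(v)\neq0$, then $H(v)$ is a central simple subalgebra of
  dimension~$9$, determined by $Q(v)$ and $N(v)$ up to an isomorphism
  that is the identity on $L$. If $J$ is a division algebra, then
  $\delta(v)\ne0$ for all $v\neq0$.
\end{lemma}

\begin{proof}
  Let $q=Q(v)$ and $\nu=N(v)$. The $V$-component of the identity
  $x^{\#\#}=N(x)x$ for $x=\ell+v$ gives
  \[
  \beta(\beta(v))=\nu v-q\beta(v),\qquad
  \beta(\beta(v),\ell v)=\bigl(T(\ell q)-\ell q\bigr)v,
  \]
  where $\beta(\,,)$ is the bilinearization of $\beta$. Hence $H(v)$
  is stable under the adjoint, with structure constants that depend
  only on $q$ and $\nu$. The Gram determinant of $v$, $\beta(v)$ for
  $b_Q$ is $-\delta(v)$. If it is nonzero, then over an algebraic
  closure the three off-diagonal Peirce spaces of $H(v)$ are
  nonsingular planes, and the first claim follows.

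  Suppose $J$ is a division algebra, $v\neq0$ and $\delta(v)=0$. Then
  $\nu\neq0$, so $q$ is invertible, and \eqref{eq:norm} gives
  $N(\frac\nu2q\inv+v)=\frac\nu2-\frac{3\nu}2+\nu=0$, a contradiction.
\end{proof}

The next result is due to Parimala, Sridharan and Thakur \cite{PST}.
We include a proof of the form in which we use it.

\begin{prop}\label{prop:PST}
  Let $J$, $J'$ be Albert algebras with the same $f_3$ and $g_3$.
  Every isomorphism from a $9$-dimensional central simple subalgebra
  of $J$ onto a subalgebra of $J'$ extends to an isomorphism $J\to J'$.
\end{prop}

\begin{proof}
  By (A3) we may assume $J=J(B,\tau,u,\mu)$ and
  $J'=J(B,\tau,u',\mu')$. For $b\in B^\times$, the map
  $(h,y)\mapsto(h,yb\inv)$ is an isomorphism from $J$ to
  $J(B,\tau,bu\tau(b),\mu\Nrd(b))$. It therefore suffices to take
  $(u,\mu)$ to $(u',\mu')$ by such substitutions.

  The form $f_3(J)$ is the $3$-fold Pfister form of the involution
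  $\sigma=\Int(u)\circ\tau$ \cite[Th.~1.8]{PR95}, and this form
  determines $\sigma$ up to conjugation \cite[(19.6)]{KMRT}. Thus
  $u'=c\,bu\tau(b)$ with $c\in F^\times$ and $b\in B^\times$. Taking
  reduced norms shows that $c^3$, hence $c$, is a norm from $K$. So we
  may assume $u'=u$. Then $\varepsilon=\mu'/\mu$ satisfies
  $\varepsilon\bar\varepsilon=1$, and $[B]\cup(\varepsilon)=0$ over
  $K$ by (A2). By the theorem of Merkurjev and Suslin
  \cite[Th.~12.2]{MS}, $\varepsilon\in\Nrd(B^\times)$. It remains to
  see that $\varepsilon$ is the reduced norm of a $\sigma$-unitary
  element.

  The reduced norms of unitary elements form a group which, as
  Merkurjev observed, contains $\Nrd(g)/\overline{\Nrd(g)}$ for all
  $g\in B^\times$. Indeed, every $g$ is a product of two elements in
  general position, so we may assume $g$ is in general position. The
  linear equation $sg+\sigma(g)s=2$ then has an invertible
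  $\sigma$-symmetric solution $s$, as it does for $g=1$. The element
  $y=sg$ commutes with $\sigma(y)$, and $y\sigma(y)\inv$ is unitary
  with the required norm. So the group contains
  $\varepsilon/\bar\varepsilon=\varepsilon^2$. It also contains
  $\Nrd(\varepsilon)=\varepsilon^3$, hence $\varepsilon$.
\end{proof}

\begin{cor}\label{cor:value}
  Let $V$, $V'$ be twisted compositions over $L$ whose Albert algebras
  have the same $f_3$ and $g_3$. If there are $v\in V$ and $v'\in V'$
  with $Q(v)=Q'(v')$, $N(v)=N'(v')$ and $\delta(v)\neq0$, then
  $V\simeq V'$.
\end{cor}

\begin{proof}
  Extend the isomorphism $H(v)\to H(v')$ given by Lemma~\ref{lem:Hv}.
\end{proof}

We also need the reduced model of Petersson and Racine \cite{PR96}, in
the following form.

\begin{lemma}\label{lem:red}
  For every twisted composition $V$ there is a twisted composition
  $V^r$ over $L$, with the same quadratic form $Q$, such that $J(V^r)$
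  is reduced.
\end{lemma}

\begin{proof}
  We may assume $J(V)$ is a division algebra. By Lemma~\ref{lem:Hv} we
  have $J(V)=J(B,\tau,u,\mu)$ with $L\subset H(B,\tau)$. The element
  $\rho=\Nrd(\mu u\inv)$ satisfies $\rho\bar\rho=\Nrd(u)$, and
  $J(B,\tau,u,\rho)$ is reduced. By \eqref{eq:tits}, the quadratic
  $L$-module $(V,Q)$ does not change when $\mu$ is replaced by $\rho$.
\end{proof}

\section{Embeddings of cubic algebras}

Garibaldi and Petersson \cite[Th.~B]{GP} proved that two embeddings of
$L$ in $J$ differ by an isotopy. Their method is to move both into a
subalgebra of dimension~$9$. We follow it, and show in addition that
the isotopy can be joined to the identity by a rational curve. (The
parametrization below resembles the rationality of the variety of
self-polar triangles, for which see \cite{KP}.)

\begin{prop}\label{prop:curve}
  Let $L\subset J$ be a cubic \'etale subalgebra with twisted
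  composition $V$, and let $V'$ be the twisted composition of a second
  embedding $i\colon L\to J$. There is an invertible element
  $\lambda(t)\in L\otimes F(t)$, defined and invertible at $t=0$ and
  $t=1$, such that
  \[
  \lambda(0)=1,\qquad V_{\lambda(1)}\simeq V',\qquad
  (J_{F(t)})^{(\lambda(t))}\simeq J_{F(t)}.
  \]
\end{prop}

\begin{proof}
  Let $\xi$ be an invertible generator of $L$, and let $v$ be the
  $V$-component of $i(\xi)$. Over an algebraic closure, $\gAut(J)$ is
  transitive on the embeddings of $L$. One of these sends $\xi$ to its
  companion matrix in $M_3^+$, for which $\delta\neq0$ by
  \eqref{eq:delta}. By density we may compose $i$ with an automorphism
  of $J$ and assume $\delta(v)\neq0$. Then $L$ and $i(L)$ both lie in
  $H=H(v)=H(B,\tau)$.

  Let $K$ be the center of $B$ and $M=L\otimes K\subset B$. By the
  Skolem--Noether theorem for maximal \'etale subalgebras, there is
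  $g\in B^\times$ with $i(\ell)=g\ell g\inv$ for $\ell\in L$. Since
  $\ell$ and $i(\ell)$ are symmetric, $\tau(g)g$ centralizes $M$.
  Being symmetric, it lies in $L$.

  For any $g\in B^\times$ with $\lambda=\tau(g)g\in L$, the map
  $h\mapsto gh\tau(g)$ is an isomorphism $H^{(\lambda)}\to H$ that
  sends $\ell\lambda\inv$ to $g\ell g\inv$. By
  Proposition~\ref{prop:PST} it extends to an isomorphism
  $J^{(\lambda)}\to J$. For our $g$ this gives $V_\lambda\simeq V'$.
  The same argument applies over $F(t)$. Let $U$ be the unitary group
  of $(B,\tau)$. It now suffices to find $g(t)\in B\otimes F(t)$ with
  $\tau(g(t))g(t)\in L\otimes F(t)$, $g(0)\in U(F)$ and
  $g(1)\in U(F)g$.

  Decompose $B=M\oplus M^\perp$ with respect to the reduced trace, and
  let $\operatorname{pr}$ be the projection on $M^\perp$. For
  $z\in M^\perp$ consider the map of $6$-dimensional $F$-spaces
  \[
  A_z\colon M\to H\cap M^\perp,\qquad m\mapsto\tau(m)z+\tau(z)m.
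  \]
  The element $y=m+z$ satisfies $\tau(y)y\in L$ if and only if
  \begin{equation}\label{eq:linear}
    A_z(m)=-\operatorname{pr}\bigl(\tau(z)z\bigr).
  \end{equation}
  Let $\Omega\subset B$ be the open set of the $m+z$ for which $A_z$
  is bijective. It is stable under right multiplication by $M^\times$.
  We claim that it meets $U$ and $Ug$. To check this we may assume $F$
  algebraically closed. Then $\tau(g)g=\tau(m)m$ for some
  $m\in M^\times$, so $Ug=Um$ and it is enough to consider $U$. We
  have $B=M_3\times M_3$ with $\tau(x,y)=(y^t,x^t)$, and $M$ is the
  diagonal. Let $\pi$ be the matrix of a $3$-cycle. Then
  $z=(\pi,\pi)$ lies in $U\cap M^\perp$, and the first component of
  $A_z(m_1,m_2)$ is $m_2\pi+\pi^tm_1$, which vanishes only if
  $m_1=m_2=0$. This proves the claim.

  By density there are $m_0+z_0\in U(F)\cap\Omega$ and
  $m_1+z_1\in U(F)g\cap\Omega$. Put $z(t)=(1-t)z_0+tz_1$, and let
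  $m(t)$ be the solution of \eqref{eq:linear} for $z=z(t)$. It is
  defined at $0$ and $1$, with values $m_0$ and $m_1$. Take
  $g(t)=m(t)+z(t)$.
\end{proof}

For parts (1) and (3) of the following corollary, compare \cite{PR84}.

\begin{cor}\label{cor:first}
  Let $J$ be an Albert algebra with $f_3(J)=0$.
  \begin{enumerate}
  \item If $J=J(V)$, then $V_\lambda\simeq V$ for all
    $\lambda\in L^\times$.
  \item Any two embeddings of a cubic \'etale algebra in $J$ are
    conjugate under an automorphism of $J$.
  \item If $J$ is a division algebra and $E/F$ is a cubic field
    extension such that $J_E$ is reduced, then $E$ embeds in $J$.
  \end{enumerate}
\end{cor}

\begin{proof}
  (1) Over a field factor of $L$, the algebra $J$ is split and $L$
  acquires a primitive idempotent $e$. The corresponding component of
  $-Q$ is an $8$-dimensional subform of the hyperbolic
  $10$-dimensional norm form on the Peirce $0$-space of $e$, so it is
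  isotropic. Hence the $F$-points of the cone $Q=0$ are dense in it.
  The form $N$ does not vanish identically on this cone, as the matrix
  of a $3$-cycle shows. Choose $v$ with $Q(v)=0$ and $N(v)\neq0$, and
  apply Corollary~\ref{cor:value} to $v\in V$ and
  $\lambda\inv v\in V_\lambda$.

  (2) This follows from (1) and Proposition~\ref{prop:curve}.

  (3) The variety of nonzero $w\in J_E$ with $w^\#=0$ has an
  $E$-point and is homogeneous under the structure group. By density
  we may choose such a $w$ for which $y=\Tr_{E/F}(w)$ is invertible.
  In the isotope $J^{(u)}$, $u=y\inv$, the conjugates $w_1$, $w_2$,
  $w_3$ of $w$ have adjoint $0$ and sum $1$. So $\sum a_iw_i$ has norm
  $a_1a_2a_3$, and each $w_i$ has trace~$1$. Thus the $w_i$ are
  idempotents, and they are orthogonal since their sum is~$1$. It
  follows that $a\mapsto\Tr_{E/F}(aw)$ embeds $E$ in $J^{(u)}$.
  Finally, $u$ lies in a cubic subfield of $J$, so $J^{(u)}\simeq J$
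  by~(1).
\end{proof}

\section{Albert algebras over the affine line}\label{sec:line}

For a closed point $P$ of the affine line over $F$, we denote by
$F(P)$ its residue field, by $O_P$ its completed local ring, and by
$F_P$ the fraction field of $O_P$. An \emph{order} in an Albert
algebra over $F_P$ is a lattice that is an Albert algebra over $O_P$.

\begin{lemma}\label{lem:patch}
  Let $\calJ$ be an Albert algebra over $F(t)$. Suppose given an order
  $\calO_P\subset\calJ_{F_P}$ for each $P$, almost all of them being
  the completions of a single $F[t]$-lattice. Then
  $\calO=\calJ\cap\bigcap_P\calO_P$ has completions $\calO_P$, and
  $\calO\simeq J_0\otimes F[t]$ for some Albert algebra $J_0$ over $F$.
\end{lemma}

\begin{proof}
  The module $\calO$ is a lattice with the given completions, so it is
  an Albert algebra over $F[t]$. It thus defines a torsor on the
  affine line under the split group of type~$\mathrm{F}_4$. In
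  characteristic~$0$, every torsor on $\mathbb{A}^1_F$ under a
  connected reductive $F$-group comes from $F$, by the theorem of
  Raghunathan and Ramanathan \cite{RR}.
\end{proof}

The next lemma is a statement of Cassels--Pfister type, in the spirit
of \cite{Ro}.

\begin{lemma}\label{lem:CP}
  Let $J$, $J'$ be Albert division algebras with $f_3(J')=0$ and
  $g_3(J)=g_3(J')$. Let $y$, $z\in J$ with $z\notin F$. There exist
  $y'$, $z'\in J'$ such that
  \[
  N'(X-y'-tz')=N(X-y-tz)\qquad\text{in $F[X,t]$.}
  \]
\end{lemma}

\begin{proof}
  The element $y+tz$ generates a cubic subfield $E$ of the division
  algebra $J_{F(t)}$. Since $J_E$ is reduced, so is $J'_E$ by (A2). By
  Corollary~\ref{cor:first}(3) there is $x'\in J'_{F(t)}$ with
  characteristic polynomial $\phi=N(X-y-tz)$.

  For each $P$ we find an order containing $x'$. If $x'$ is regular at
  $P$, we take $J'\otimes O_P$. If $x'$ has a pole at $P$, then
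  $J'_{F(P)}$ is not a division algebra, because $N'(x')$ has no pole.
  So $J'_{F(P)}$ is split, and $J'\otimes O_P$ contains $M_3(O_P)^+$,
  hence the companion matrix of $\phi$. By
  Corollary~\ref{cor:first}(2) over $F_P$, an automorphism maps this
  matrix to $x'$, and we take the image of $J'\otimes O_P$ under it.

  In Lemma~\ref{lem:patch} we have $J_0\simeq J'$, as one sees at a
  rational point where $x'$ is regular. We may therefore assume
  $x'\in J'\otimes F[t]$. Since $N'$ is anisotropic and $N'(x')$ has
  degree~$3$, the degree of $x'$ is~$1$.
\end{proof}

\begin{defn}
  Let $L$ be a finite field extension of $F$. Let $W$, $W'$ be
  $L$-vector spaces with quadratic forms $Q$, $Q'$ over $L$ and cubic
  forms $N$, $N'$ over $F$. A \emph{coincidence} over an extension
  $E/F$ is a pair $(w,w')\neq(0,0)$ in $W_E\oplus W'_E$ such that
  $Q(w)=Q'(w')$ and $N(w)=N'(w')$.
\end{defn}

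\begin{prop}\label{prop:prime}
  Let $V$, $V'$ be twisted compositions over a cubic field $L$. Assume
  that $J=J(V)$ and $J'=J(V')$ are division algebras with $f_3=0$ and
  with the same $g_3$. Then $V$ and $V'$ have a coincidence over a
  finite extension of degree prime to~$3$.
\end{prop}

\begin{proof}
  Let $\xi$ generate $L$, let $v_0$, $v_1\in V$ be linearly
  independent over $F$, and put $v=v_0+sv_1$, with $s$ an
  indeterminate. Lemma~\ref{lem:CP} over $F(s)$ gives $y'$,
  $z'\in J'_{F(s)}$ with
  \[
  N'(X-y'-tz')=N(X-v-t\xi).
  \]
  The terms of degree~$3$ in $(X,t)$ show that $z'$ has the same
  characteristic polynomial as $\xi$. By Corollary~\ref{cor:first}(2)
  we may assume $z'=\xi$. Write $y'=\ell'+v'$ and $x=X-t\xi$. By
  \eqref{eq:norm},
  \[
  N(x-\ell')-T\bigl((x-\ell')Q'(v')\bigr)-N'(v')
  =N(x)-T\bigl(xQ(v)\bigr)-N(v).
  \]
  The terms of degree~$2$ give $T(x^\#\ell')=0$. Since the
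  coefficients of $x^\#$ span $L$, we get $\ell'=0$. The remaining
  terms then give
  \[
  N'(v')=N(v),\qquad Q(v)-Q'(v')=h\eta,
  \]
  where $\eta\in L$ spans the orthogonal of $F+F\xi$ and $h\in F(s)$.

  We regard $v$, $v'$ and $h$ as rational sections over
  $\mathbb{P}^1_F$ of $V\otimes\calO(1)$, $V'\otimes\calO(1)$ and
  $\calO(2)$. The section $v$ is regular and vanishes nowhere. Let $P$
  be a closed point of degree prime to~$3$. The form $N'$ is
  anisotropic over $F(P)$ and $N'(v')=N(v)$ is regular at $P$, so $v'$
  is regular at $P$, and so is $h$. If $h\neq0$, its divisor has
  degree~$2$, so it involves some $P$ of degree prime to~$3$. This
  point is then a zero of $h$. If $h=0$, take any rational point $P$.
  In both cases $(v(P),v'(P))$ is a coincidence over $F(P)$.
\end{proof}

\section{Descent from extensions of degree prime to 3}

The following lemma is the central step of the paper.

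\begin{lemma}\label{lem:descent}
  Let $L/F$ be a field extension of degree $1$ or $3$, and let
  $(W,Q,N)$ and $(W',Q',N')$ be as in the preceding definition, with
  $(W,Q)\simeq(W',Q')$ of dimension $m>0$ over $L$. Let $E/F$ be a
  field extension of degree $n>1$ prime to~$3$. Suppose there is an
  $L\otimes E$-linear map $f\colon W_E\to W'_E$ with $Q'\circ f=Q$ and
  $N'\circ f=N$. Then there is a coincidence over an extension of
  degree at most $n/2$ and prime to~$3$.
\end{lemma}

\begin{proof}
  Write $E=F(\theta)$, and let $p\in F[t]$ be the minimal polynomial
  of $\theta$. Consider the $L[t]$-module
  \[
  \Lambda=\bigl\{(w,w')\in(W\oplus W')\otimes F[t]\ \big|\
  f(w(\theta))=w'(\theta)\bigr\}.
  \]
  For $(w,w')\in\Lambda$, both $Q(w)-Q'(w')\in L[t]$ and
  $N(w)-N'(w')\in F[t]$ are divisible by $p$. The subspace $\Lambda_d$
  of elements of degree at most $d$ satisfies
  \[
  \dim_L\Lambda_d\geq2m(d+1)-mn.
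  \]

  We first find a nonzero element of $\Lambda$, of degree at most
  $n/2$, with $Q(w)=Q'(w')$. Any nonzero element of degree less than
  $n/2$ will do, because $Q(w)-Q'(w')$ then has degree less than $n$.
  Such an element exists if $n$ is odd, since
  $\dim_L\Lambda_{(n-1)/2}\geq m$. Suppose that $n=2d$ and
  $\Lambda_{d-1}=0$. The map $\Lambda_d\to W\oplus W'$ that takes the
  coefficient of $t^d$ is injective, hence bijective by the dimension
  bound. Choose the element whose leading coefficient is a nonzero
  isotropic vector of $Q\perp-Q'$. Again $Q(w)-Q'(w')$ has degree less
  than $n$, so it is zero.

  Among the nonzero $(w,w')\in\Lambda$ with $Q(w)=Q'(w')$, take one of
  least degree $e$. Then $e\leq n/2$. This element is not divisible by
  any irreducible $r\in F[t]$. Indeed, such an $r$ has degree at most
  $e<n$, so $r(\theta)\neq0$ and the quotient would again lie in
  $\Lambda$.

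  Let $R=N(w)-N'(w')$. If the coefficient of $t^{3e}$ in $R$ is zero,
  the leading coefficient of $(w,w')$ is a coincidence over $F$.
  Otherwise $R/p$ has degree $3e-n$, which is prime to~$3$ and at most
  $n/2$. So $R/p$ has an irreducible factor of degree prime to~$3$,
  and the value of $(w,w')$ at a root of this factor is a coincidence.
\end{proof}

\begin{thm}\label{thm:twisted}
  Let $V$, $V'$ be twisted compositions over a cubic field $L$ whose
  Albert algebras are division algebras. If $Q\simeq Q'$ and
  $g_3(J(V))=g_3(J(V'))$, then $V\simeq V'$.
\end{thm}

\begin{proof}
  The two Albert algebras have isometric trace forms, hence the same
  $f_3$. Over an extension of degree prime to~$3$ they remain division
  algebras. Both vectors of a coincidence over such an extension are
  therefore nonzero, and Lemma~\ref{lem:Hv} and
  Corollary~\ref{cor:value} show that $V$ and $V'$ become isomorphic
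  over it.

  An extension of degree at most~$2$ kills $f_3$. By
  Proposition~\ref{prop:prime}, $V$ and $V'$ thus become isomorphic
  over some extension of degree prime to~$3$. Let $n$ be the least
  such degree. If $n>1$, Lemma~\ref{lem:descent} yields a coincidence,
  hence an isomorphism, in a smaller degree prime to~$3$. So $n=1$.
\end{proof}

\section{Classification of Albert algebras}

\begin{thm}\label{thm:albert}
  Two Albert algebras over an arbitrary field are isomorphic if and
  only if they have the same invariants $f_3$, $f_5$ and $g_3$.
\end{thm}

\subsection{Characteristic zero}\label{sub:zero}

Let $J$, $J'$ have the same invariants. By (A1) and (A2) we may assume
that both are division algebras. Their trace forms are isometric.

\begin{prop}\label{prop:common}
  If some cubic field $L$ embeds in both $J$ and $J'$, then
  $J\simeq J'$.
\end{prop}

\begin{proof}
  Write $J=J(V)$ and $J'=J(V')$, and take $V^r$, $V'^r$ as in
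  Lemma~\ref{lem:red}. The reduced algebras $J(V^r)$ and $J(V'^r)$
  have the trace forms of $J$ and $J'$, so they are isomorphic. Thus
  $V^r$ and $V'^r$ come from two embeddings of $L$ in one algebra. Let
  $\lambda(t)$ be given by Proposition~\ref{prop:curve} for these
  embeddings, and put
  \[
  \calJ=(J_{F(t)})^{(\lambda(t))}=J(V_{\lambda(t)}).
  \]
  Since $V$ and $V^r$ have the same quadratic form, we obtain two
  facts: $\lambda(1)^\#Q\simeq Q'$, and $\calJ$ has the same trace
  form as $J_{F(t)}$.

  We show that $\calJ$ has an order at every $P$. If $\lambda(t)$ is a
  unit of $L\otimes O_P$, we take $(J\otimes O_P)^{(\lambda(t))}$.
  This applies to almost all $P$, including $t=0$ and $t=1$. If
  $L\otimes F(P)$ is a field, then $\lambda(t)$ is a unit times an
  element of $F_P^\times$. Multiplying $\lambda(t)$ by a scalar does
  not change the isomorphism class of the isotope, so an order exists.
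  If $L\otimes F(P)$ is not a field, neither is $L\otimes F_P$. Then
  $\calJ_{F_P}$ and $J_{F_P}$ are reduced with isometric trace forms.
  They are therefore isomorphic, and again an order exists.

  By Lemma~\ref{lem:patch}, the fibers at $0$ and $1$ are isomorphic,
  that is, $J\simeq J(V_{\lambda(1)})$. Moreover,
  $V_{\lambda(1)}$ and $V'$ have isometric quadratic forms, and their
  Albert algebras have the same $g_3$ by (A2). By
  Theorem~\ref{thm:twisted}, $V_{\lambda(1)}\simeq V'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:albert} in characteristic $0$]
  Suppose first that $f_3(J)=0$. A cubic subfield of $J$ reduces $J$,
  hence $J'$, so it embeds in $J'$ by Corollary~\ref{cor:first}(3).
  Proposition~\ref{prop:common} then gives $J\simeq J'$.

  In general, $f_3(J)$ is killed by a quadratic extension $E$, and
  $J_E\simeq J'_E$ by the first case. Apply Lemma~\ref{lem:descent}
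  with $n=2$ and $L=F$ to the spaces of elements of trace zero in $J$
  and $J'$, equipped with the forms $T(x^2)$ and $N(x)$. The quadratic
  forms are isometric by Witt cancellation. We obtain a coincidence
  $(x,x')$ over $F$. The elements $x$ and $x'$ are nonzero, have trace
  zero, and have the same characteristic polynomial. So they generate
  isomorphic cubic fields, and Proposition~\ref{prop:common} applies.
\end{proof}

The following lemma will let us dispense with $f_5$ when we work up to
isotopy.

\begin{lemma}\label{lem:f5}
  For every cubic \'etale subalgebra $L$ of an Albert algebra $J$,
  there is $\lambda\in L^\times$ such that $f_5(J^{(\lambda)})=0$.
\end{lemma}

\begin{proof}
  The trace form of $J^{(\lambda)}$ depends only on $L$, $Q$ and
  $\lambda$, so by Lemma~\ref{lem:red} we may assume $J$ is reduced.
  By density there is $w=\ell+v$ with $w^\#=0$ and $\ell\in L^\times$.
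  Choose $\lambda\in L^\times$ with $T(\lambda\ell)=0$. In
  $J^{(\lambda)}$ the element $w$ has adjoint $0$ and trace
  $T(\lambda\ell)=0$, so it is nilpotent. Now apply (A1).
\end{proof}

\subsection{Positive characteristic}\label{sub:lift}

Let $\charac F=p>0$. Choose a complete discrete valuation ring $R$
with residue field $F$ and fraction field $K$ of characteristic~$0$.
By Hensel's lemma, torsors under a smooth affine $R$-group lift from
$F$ to $R$, uniquely up to isomorphism. We denote lifts by a tilde.
Three facts are needed.

\begin{enumerate}
\item[(L1)] There is an injective homomorphism
  $\iota\colon H^3(F,\Z/3(2))\to H^3(K,\Z/3(2))$, compatible with
  unramified extensions, such that
  $\iota(\chi\cup\{a,b\})=\tilde\chi\cup\{\tilde a,\tilde b\}$ for
  $\chi\in H^1(F,\Z/3)$ and $a$, $b\in F^\times$. It is inflation if
  $p\neq3$, and Kato's map \cite[Th.~3]{Ka} if $p=3$. We have
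  $g_3(\tilde J_K)=\iota(g_3(J))$. Indeed, over a separable extension
  of degree at most~$2$, $J$ is the first Tits construction of a
  cyclic algebra, and the formula of (A2) applies. (See \cite{Gi} for
  the general statement on Rost invariants.)
\item[(L2)] If $f_3(J)=f_3(J')$, then
  $f_3(\tilde J_K)=f_3(\tilde J'_K)$. If in addition
  $f_5(J)=f_5(J')$, then $f_5(\tilde J_K)=f_5(\tilde J'_K)$. To check
  this we may pass to a separable extension of odd degree that reduces
  $J$ and $J'$. The claims then follow from (A1), since the lift of
  $\Her_3(C,\Gamma)$ is $\Her_3(\tilde C,\tilde\Gamma)$.
\item[(L3)] A torsor under a reductive $R$-group is trivial if it has
  a $K$-point (Nisnevich \cite{Ni}; see also \cite{Gu}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:albert} in characteristic $p$]
  If $J$ and $J'$ have the same invariants, so do $\tilde J_K$ and
  $\tilde J'_K$, by (L1) and (L2). These algebras are therefore
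  isomorphic. By (L3) we have $\tilde J\simeq\tilde J'$, hence
  $J\simeq J'$.
\end{proof}

\begin{cor}
  Let $J$, $J'$ be Albert algebras over an arbitrary field.
  \begin{enumerate}
  \item They are isotopic if and only if they have the same $f_3$ and
    $g_3$.
  \item They are isomorphic if they become isomorphic over finite
    extensions whose degrees have greatest common divisor~$1$.
  \end{enumerate}
\end{cor}

\begin{proof}
  (1) In characteristic~$0$, pass to isotopes with $f_5=0$ by
  Lemma~\ref{lem:f5}. In characteristic~$p$, lift and apply (L3) to
  the isotopies $\tilde J\to\tilde J'$, which form a torsor under the
  structure group.

  (2) An extension of odd degree detects $f_3$ and $f_5$, and one of
  degree prime to~$3$ detects $g_3$.
\end{proof}

\section{Groups of type $\mathrm{D}_4$ with trivial Tits algebras}

A simply connected group and its adjoint quotient have the same
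automorphisms, so from now on our groups are simply connected.

For a cubic \'etale subalgebra $L$ of an Albert algebra $J$, let
$G(J,L)$ be the group of automorphisms of $J$ that fix $L$ pointwise.
It is simply connected of type~$\mathrm{D}_4$, with cubic algebra $L$.
The pairs $(J,L)$ are classified by $H^1(F,\gSpin_8\rtimes\Sym_3)$;
see \cite[\S38.A]{KMRT} and \cite{GP}. The map
$\gSpin_8\rtimes\Sym_3\to\gAut(\gSpin_8)$ is surjective, and its
kernel is the center of $\gSpin_8$. The associated sequences in flat
cohomology show that the groups $G(J,L)$ are exactly the groups of
type~$\mathrm{D}_4$ with trivial Tits algebras. They also show that
$G(J,L)$ determines $(J,L)$ up to twisting by
$H^1(F,Z)=L^\times/F^\times L^{\times2}$, where $Z$ is the center of
$G(J,L)$. The twist by $\lambda\in L^\times$ is $(J^{(\lambda)},L)$.
By (A2) we may therefore define, for $G=G(J,L)$,
\[
f_3(G)=f_3(J),\qquad g_3(G)=g_3(J).
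\]
If $L$ is split, then $G\simeq\gSpin(n)$ with $n=f_3(G)$, and
$g_3(G)=0$.

\begin{thm}\label{thm:groups}
  Two simply connected groups of type~$\mathrm{D}_4$ with trivial Tits
  algebras over an arbitrary field are isomorphic if and only if they
  have isomorphic cubic algebras and the same invariants $f_3$ and
  $g_3$.
\end{thm}

\begin{proof}
  Let $G=G(J,L)$ and $G'=G(J',L)$ have the same invariants. Suppose
  first that $\charac F=0$. By Lemma~\ref{lem:f5} we may assume
  $f_5(J)=f_5(J')=0$, so $J\simeq J'$ by Theorem~\ref{thm:albert}.
  Proposition~\ref{prop:curve} then gives $\lambda\in L^\times$ and an
  isomorphism $J^{(\lambda)}\to J'$ that is the identity on $L$. Hence
  there is an isomorphism $G\to G'$ that induces the identity on $L$.

  In characteristic~$p$, lift both pairs to $R$. The isomorphisms
  $\tilde G\to\tilde G'$ that induce the identity on $\tilde L$ form a
  torsor under the adjoint group of $\tilde G$. By (L1), (L2) and the
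  first case, this torsor has a $K$-point. It is trivial by (L3).
\end{proof}

\section{From symmetric compositions to Albert algebras}

A \emph{symmetric composition} $\Sigma=(S,n,\star)$ will always be
normalized and of dimension~$8$. Thus $n=n_\Sigma$ is a nonsingular
quadratic form, $n(x\star y)=n(x)n(y)$, and
$b_n(x\star y,z)=b_n(x,y\star z)$. We recall the classification, due
to Petersson, Elduque, Myung and P\'erez, from \cite[\S9]{CKT}, and we
attach to each $\Sigma$ a class $a(\Sigma)\in H^2(F,\Z/3(2))$.

Compositions of \emph{type}~I are para-octonion algebras, and there is
exactly one for each $3$-fold Pfister form. For these we put
$a(\Sigma)=0$. The others are of \emph{type}~II.

If $\charac F\neq3$ and $F$ contains a primitive cube root of unity
$\omega$, the compositions of type~II correspond bijectively to the
central simple algebras $A$ of degree~$3$. The composition $\Sigma(A)$
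is defined on the elements of trace zero by
\[
x\star y=\frac{yx-\omega xy}{1-\omega}-\tfrac13\Trd(xy),
\]
and its norm is hyperbolic. We put $a(\Sigma(A))=[A]\otimes\omega$. If
$\omega\notin F$, they correspond to the central simple
$F(\omega)$-algebras $B$ of degree~$3$ with a unitary
$F(\omega)/F$-involution, and they become $\Sigma(B)$ over
$F(\omega)$. Conjugation changes the signs of both $[B]$ and $\omega$,
so $[B]\otimes\omega$ descends to a unique class $a(\Sigma)$ over $F$.

If $\charac F=3$, every composition of type~II belongs to a family
$\dia_{a,b}$, with $a$, $b\in F^\times$. This family has hyperbolic
norm and is defined over $\Z[a^{\pm1},b^{\pm1}]$. Over a field of
characteristic~$0$ containing $\omega$, it gives $\Sigma(A)$ for the
symbol algebra $A=(a,b)_\omega$. We choose a presentation
$\Sigma\simeq\dia_{a,b}$ and put $a(\Sigma)=\{a,b\}$. Only the
products $\chi\cup a(\Sigma)$ will be used, and
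Proposition~\ref{prop:inv} shows that they do not depend on this
choice.

\medskip

Let $J(\Sigma)=F^3\oplus S^3$, with unit $(1,1,1;0,0,0)$ and norm
\[
N(\alpha_1,\alpha_2,\alpha_3;x_1,x_2,x_3)=
\alpha_1\alpha_2\alpha_3-\sum_i\alpha_in(x_i)+b_n(x_1,x_2\star x_3).
\]
If $n(u)=1$, the product $(u\star x)\star(y\star u)$ makes $S$ an
octonion algebra $C$ with norm $n$. It follows that $J(\Sigma)$ is
isomorphic to the Albert algebra $\Her_3(C,1)$. The group
$G(J(\Sigma),F^3)\simeq\gSpin(n)$ consists of the triples of
isometries $(h_1,h_2,h_3)$ with $h_1(x\star y)=h_2(x)\star h_3(y)$.
The cyclic shift of the indices is an automorphism of order~$3$ of
$J(\Sigma)$. Conjugation by it permutes the $h_i$ cyclically, so it is
the trialitarian automorphism $\rho_\star$ of \cite[\S4, \S8]{CKT}.

For $\chi\in H^1(F,\Z/3)$, let $L_\chi$ be the corresponding cubic
algebra. Twisting $(J(\Sigma),F^3)$ by $\chi$ through the shift gives
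a pair $(J(\Sigma,\chi),L_\chi)$. Its group $G(\Sigma,\chi)$ inherits
a trialitarian automorphism $\rho_{\Sigma,\chi}$.

In characteristic different from~$2$, the following proposition is
essentially the main result of \cite{KT}.

\begin{prop}\label{prop:pairs}
  The map $(\chi,\Sigma)\mapsto(G(\Sigma,\chi),\rho_{\Sigma,\chi})$,
  with $\Sigma$ taken up to isomorphism, is a bijection onto the set
  of isomorphism classes of pairs $(G,\rho)$, where $G$ is simply
  connected of type~$\mathrm{D}_4$ and $\rho$ is a trialitarian
  automorphism of $G$.
\end{prop}

\begin{proof}
  The action of $\rho$ makes the scheme of extremal vertices of the
  Dynkin diagram a $\Z/3$-torsor. Its class is an invariant of
  $(G,\rho)$. We can twist $(G,\rho)$ through $\rho$ by any
  $\chi\in H^1(F,\Z/3)$, and with the appropriate sign convention this
  adds $\chi$ to the invariant. Twisting by $\chi$ and twisting by
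  $-\chi$ are inverse operations on isomorphism classes. So it
  suffices to treat pairs with invariant~$0$, i.e., those with $G$ of
  inner type.

  In this case the three Tits classes in the Brauer group of $F$ have
  order dividing~$2$ and sum~$0$. They are permuted cyclically by
  $\rho$, so they are equal, hence zero. Thus $G\simeq\gSpin(n)$ for a
  unique $3$-fold Pfister form $n$. By \cite[Th.~5.8, Th.~6.4]{CKT},
  the map $\star\mapsto\rho_\star$ is a bijection from the isomorphism
  classes of symmetric compositions of norm $n$ to the conjugacy
  classes of trialitarian automorphisms of this group.
\end{proof}

\begin{prop}\label{prop:inv}
  We have $f_3(J(\Sigma,\chi))=n_\Sigma$ and
  $g_3(J(\Sigma,\chi))=\pm\,\chi\cup a(\Sigma)$, with a sign that does
  not depend on $\Sigma$ or $\chi$.
\end{prop}

\begin{proof}
  The first formula can be checked over an extension of odd degree
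  that splits $\chi$, where it is clear. If $\Sigma$ is of type~I, the
  element $(1,1,1;1,1,1)$ is fixed by the shift and has norm
  $1-3+2=0$. So $J(\Sigma,\chi)$ is reduced and $g_3=0$.

  Let $\Sigma$ be of type~II, and suppose $\charac F=0$. We may adjoin
  $\omega$ and assume $\Sigma=\Sigma(A)$. The computation is then
  known; see \cite[Rem.~2.1]{KT}. Explicitly, the norm of
  $J(A,1)=A^3$ is $\sum\Nrd(a_i)-\Trd(a_0a_1a_2)$. Its subalgebra of
  scalar triples is split \'etale, and the map
  \[
  (x_1,x_2,x_3)\mapsto\tfrac13\sum_k(x_k,\omega^{-k}x_k,\omega^kx_k)
  \]
  extends to an isomorphism $J(\Sigma)\to J(A,1)$. This isomorphism
  carries the shift to $(a_0,a_1,a_2)\mapsto(a_0,\omega
  a_1,\omega^2a_2)$ or to its inverse. If $\chi\otimes\omega=(c)$, the
  twist is therefore $J(A,c^{\pm1})$, and (A2) gives the formula.

  In characteristic $p$, lift $\chi$ and $\Sigma$ to $R$. To lift
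  $\Sigma$, we lift the algebra of degree~$3$ (with its involution) if
  $p\neq3$, and the parameters $a$, $b$ if $p=3$. The formula over $K$
  and (L1) give the formula over $F$.
\end{proof}

The sign only reflects conventions, and we absorb it in the definition
of $a(\Sigma)$.

\section{Classification of trialitarian automorphisms}

\begin{thm}\label{thm:main}
  Let $G$ be a simply connected or adjoint simple group of
  type~$\mathrm{D}_4$ over an arbitrary field $F$, with cubic algebra
  $L$. If $G$ has a trialitarian automorphism, then its Tits algebras
  are trivial and $L$ is split or a cyclic field.

  Under these two conditions, the conjugacy classes of trialitarian
  automorphisms in $\gAut(G)(F)$ are in one-to-one correspondence with
  the pairs $(\chi,\Sigma)$, where $\chi\in H^1(F,\Z/3)$ and $\Sigma$
  is an isomorphism class of symmetric compositions, such that
  \[
  L_\chi\simeq L,\qquad n_\Sigma\simeq f_3(G),\qquad
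  \chi\cup a(\Sigma)=g_3(G).
  \]
\end{thm}

\begin{proof}
  The conjugacy classes are the isomorphism classes of pairs
  $(G',\rho)$ with $G'\simeq G$. By Proposition~\ref{prop:pairs} they
  correspond to the $(\chi,\Sigma)$ with $G(\Sigma,\chi)\simeq G$.
  Since $G(\Sigma,\chi)=G(J(\Sigma,\chi),L_\chi)$, this proves the
  first statement. The second follows from Theorem~\ref{thm:groups}
  and Proposition~\ref{prop:inv}.
\end{proof}

If $L$ is split, then $\chi=0$, the last condition is empty, and we
are back to the theorem of \cite{CKT}. To conclude, we spell out the
case where $L$ is a cyclic field and the Tits algebras are trivial.
There are then two possible classes $\pm\chi$, one for each generator
of the Galois group. We give each automorphism the type of its
symmetric composition.

\subsection{Type I}

Automorphisms of type~I exist if and only if $g_3(G)=0$. In that case
they form exactly two conjugacy classes, which are inverse to each
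other.

\subsection{Type II}

Suppose $F$ contains a primitive cube root of unity, and write
$L=F(\sqrt[3]{c})$. Automorphisms of type~II can exist only if
$f_3(G)=0$. Their conjugacy classes then correspond to the pairs
$(\varepsilon,A)$, where $\varepsilon=\pm1$ and $A$ is a central
simple algebra of degree~$3$, taken up to isomorphism, such that
\[
[A]\cup(c)=\varepsilon\,g_3(G).
\]
If $\charac F=3$, we again need $f_3(G)=0$. The classes then
correspond to the pairs consisting of a sign $\varepsilon$ and an
isomorphism class of compositions $\dia_{a,b}$ with
$\chi\cup\{a,b\}=\varepsilon\,g_3(G)$. In the remaining case
$\omega\notin F$, the algebra $A$ is replaced by an algebra with
unitary involution over $F(\omega)$. The cup product condition is then
read over $F(\omega)$, and the norm of the associated composition must
be $f_3(G)$.

\end{document}
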